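\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[toc,page]{appendix}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{notation}[theorem]{Notation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\title{Martingale problems, Markov processes with given marginals
and related deterministic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

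{\bf Abstract.}
We prove that every solution of a martingale problem has the same
one-dimensional marginals as some Markov solution of the same problem.
The state space is Polish, the data are Borel, and the only assumption is
that countably many test functions separate points. It follows that
Kellerer's theorem on Markov martingales with given marginals holds in every
dimension. The superposition principle for Fokker--Planck equations and
Gy\"ongy's Markovian projection can be realized by a Markov process, with no
uniqueness, continuity or ellipticity. Uniqueness among Markov solutions
implies uniqueness. Finally, semilinear Pseudo-PDEs have decoupled mild
solutions along the marginals of any solution of the martingale problem.

\bigskip
{\bf MSC 2020} Classification. 60J25; 60G44; 60H10; 60H30; 35Q84; 49Q22.

\bigskip
{\bf KEY WORDS AND PHRASES.} Martingale problem; Markov selection;
Kellerer's theorem; superposition principle; Markovian projection;
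decoupled mild solution.

\section{Introduction}

Since the work of Stroock and Varadhan \cite{SV}, the usual way to attach a
process $X$ to an operator $(\D(a),a)$ and a clock $V$ has been to require that
\begin{equation}\label{IntroMP}
M[\phi]_t:=\phi(t,X_t)-\int_0^t a(\phi)(r,X_r)\,dV_r
\end{equation}
be a martingale for every $\phi\in\D(a)$. When $X$ is a Markov process, it can
be used to solve deterministic equations. Extending the theory of Pardoux and
Peng \cite{PP}, Barrasso and Russo \cite{BR} used backward stochastic
differential equations (BSDEs) driven by a c\`adl\`ag martingale to solve the
{\it Pseudo-PDE}
\begin{equation}\label{IntroPDE}
a(u)+f(\cdot,\cdot,u,\Gamma^\psi(u))=0,\qquad u(T,\cdot)=g,
\end{equation}
where $\Gamma^{\psi}(u)=(a(u\psi_i)-ua(\psi_i)-\psi_ia(u))_{i\le d}$. Their
{\it decoupled mild solutions} are defined through transition kernels. They
do not need the martingale problem to be well-posed, but they must assume that
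a Markov family of solutions is given, and they note that different families
could give different solutions \cite[Remark 6.3]{BR}. This raises two
questions. Does a Markov solution exist as soon as a solution exists? Which
evolutions of the marginal laws do Markov solutions produce?

Several sufficient conditions for the Markov property are known. It holds
under well-posedness \cite[Theorem 4.4.2]{EK}, which can fail even for
uniformly elliptic diffusions \cite{Nad}. Krylov's selection \cite{Kry},
\cite[Chapter 12]{SV} needs compact sets of solutions and does not allow one to
prescribe the marginals. Prescribed marginals have been treated when they are
extremal among the solutions of the forward equation \cite{Bor,RR}, and by
minimizing the entropy relative to a Markov reference law \cite{ABG}.

Our main result, Theorem \ref{Main}, answers both questions with none of these
conditions.

\medskip\noindent
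{\it If countably many functions of $\D(a)$ separate points, then for every
solution of the martingale problem there is a Markov solution which has the
same law at each fixed time.}

\medskip
The theorem and the selection principle behind it settle the following
problems which, to our knowledge, were open.
\begin{enumerate}
\item Kellerer \cite{Kel} proved in 1972 that laws on $\R$ which increase in
convex order are the marginals of a Markov martingale. His proof, like the later
one of Lowther \cite{Low}, uses Lipschitz transition kernels and is specific to
the line. On $\R^d$, Hirsch and Roynette \cite{HR} constructed a martingale
without the Markov property. Pammer, Robinson and Schachermayer \cite{PRS}
constructed a strong Markov martingale after a Gaussian regularization of the
marginals. Theorem \ref{Kellerer} proves Kellerer's statement on $\R^d$ for the
given marginals.
\item The superposition principle \cite{AGS,Fig,Tre} represents a solution of a
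Fokker--Planck equation by a weak solution of an SDE. The mimicking theorems of
Gy\"ongy \cite{Gyo} and of Brunick and Shreve \cite{BS} do the same for the
marginals of an It\^o process. In spite of the name {\it Markovian projection},
the weak solutions they provide need not be Markov. By Theorem
\ref{Superposition} and Corollary \ref{Gyongy}, a Markov one always exists.
\item McKean \cite{McK} proposed to represent nonlinear parabolic equations by
nonlinear Markov processes. Rehmeier and R\"ockner \cite{RR} did so for flows of
solutions satisfying an extremality condition. Theorem \ref{McKean} removes that
condition.
\item Lisini \cite{Lis} represented absolutely continuous curves in Wasserstein
space by processes of minimal energy. Boubel and Juillet \cite{BJ} obtained a
Markov representative on $\R$. Theorem \ref{Wasserstein} gives one on any
complete separable metric space.
\end{enumerate}

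The Markov property is meant throughout in the ordinary sense, which is
Kellerer's: at each deterministic time, past and future are independent given
the present. For the right-continuous filtration we obtain it outside a
countable set of times. That set cannot be removed, so the strong Markov
property fails in general; see Remark \ref{Sharp}. The non-existence example
on $\R^4$ in \cite{PRS} concerns this stronger, right-continuous form of the
property.

A law can be made Markov at finitely many times by cutting and pasting, as in
\cite{Kel,BJ}. The difficulty is that conditional independence is lost under
weak limits, and those works overcome it by using special classes of kernels
on $\R$. We take instead a minimal closed set of laws which is stable under
pasting. Minimality forces the almost Markov laws to be dense in that set, and
Baire's theorem then gives a Markov law. The use of a minimal set for a
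separately continuous operation is borrowed from Ellis' lemma on idempotents
\cite{Ell}. The use of Baire category in the absence of joint continuity is in
the spirit of Namioka \cite{Nam}.

Section \ref{S2} fixes notation. Section \ref{S3} proves the selection
principle, Theorem \ref{Selection}. Section \ref{S4} states the main theorem,
whose reduction to Theorem \ref{Selection} is given in Appendix \ref{A}, and
derives a uniqueness criterion. Section \ref{S5} returns to \eqref{IntroPDE}.
Section \ref{S6} treats the four problems above.

\section{Preliminaries and notations}\label{S2}

Let $S$ be a Polish space and $I\subset\R$.
\begin{itemize}
\item A {\bf law} is a probability on the product $\sigma$-field of $S^I$. The
canonical process is $X$, unless stated otherwise.
\item The $\sigma$-fields $\F_t$, $\F^t$ and $\F_{s,t}$ are generated by the
$X_r$ with $r\le t$, with $r\ge t$ and with $s\le r\le t$ respectively.
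\item A {\bf product} is a random variable $\prod_{i=1}^nh_i(X_{t_i})$ with
$h_i$ bounded and Borel.
\item For a family $\mu=(\mu_t)_{t\in I}$ of probabilities on $S$, $\M(\mu)$ is
the set of laws under which $X_t\sim\mu_t$ for all $t$. It carries the topology
of weak convergence of the finite-dimensional distributions.
\item For $P\in\M(\mu)$ and $s\le t$ we put
$P_{s,t}[g](x):=\E^P[g(X_t)|X_s=x]$. This function is defined $\mu_s$-a.e.
\item We will use the standard fact that a process which is continuous in
probability outside a countable set has a jointly measurable modification.
\end{itemize}

\begin{definition}
A law $P$, or a process with that law, is {\bf Markov} if
$\E^P[g(X_t)|\F_s]=\E^P[g(X_t)|X_s]$ a.s. for all $s<t$ in $I$ and all bounded
Borel $g$. Equivalently, $\F_s$ and $\F^s$ are conditionally independent given
$X_s$, for every $s\in I$.
\end{definition}

\begin{definition}
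Let $P,Q\in\M(\mu)$ and $r\in I$. The {\bf concatenation} $P\otimes_rQ$ is the
element of $\M(\mu)$ such that
\begin{equation}\label{Concat}
\E^{P\otimes_rQ}[HG]=\int_S\E^P[H|X_r=x]\,\E^Q[G|X_r=x]\,\mu_r(dx)
\end{equation}
for all bounded $\F_r$-measurable $H$ and bounded $\F^r$-measurable $G$.
\end{definition}

It exists by Kolmogorov's extension theorem. It agrees with $P$ on $\F_r$ and
with $Q$ on $\F^r$, and it makes these $\sigma$-fields conditionally independent
given $X_r$. Hence, for $t\ge r$ and bounded $\F^r$-measurable $G$,
\begin{equation}\label{CondConcat}
\E^{P\otimes_rQ}[G|\F_t]=\E^Q[G|\F_{r,t}].
\end{equation}
In particular, a concatenation of two Markov laws is Markov.

\begin{lemma}\label{Topology}\leavevmode
\begin{enumerate}
\item $\M(\mu)$ is a compact Hausdorff space.
\item If $H$ is a product and $g\in L^1(\mu_t)$, then $P\mapsto\E^P[Hg(X_t)]$
is continuous on $\M(\mu)$.
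\item $P\otimes_rQ$ is continuous in $P$ for fixed $Q$, and in $Q$ for fixed $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The couplings of finitely many $\mu_t$ form a compact set by Prokhorov's
theorem, and $\M(\mu)$ is the projective limit of these sets. This gives item 1.

For item 2, truncate $g$, and approximate each factor in $L^1$ of the
corresponding marginal by a continuous function with the same bound. The
marginals are fixed, so the error is small uniformly on $\M(\mu)$.

The expectations of products generate the topology. Each product can be written
$HG$, with products $H$ and $G$ as in \eqref{Concat}. Let $p$ and $q$ be the two
conditional expectations appearing there. The right-hand side of \eqref{Concat}
equals both $\E^P[Hq(X_r)]$ and $\E^Q[p(X_r)G]$, so item 3 follows from item 2.
\end{proof}

\section{A Markov selection principle with fixed marginals}\label{S3}

In this section the index set is a compact set $J\subset\R$, and $\rho$ is a
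bounded metric inducing the topology of $S$.

\begin{hypothesis}\label{HypClass}
The set $\K\subset\M(\mu)$ satisfies the following.
\begin{enumerate}
\item It is non-empty and closed.
\item $P\otimes_rQ\in\K$ for all $P,Q\in\K$ and $r\in J$.
\item $\sup\{\E^P[\rho(X_s,X_t)]:P\in\K,\ |t-s|\le\delta\}\to0$ as $\delta\to0$.
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{Selection}
Every set $\K$ satisfying Hypothesis \ref{HypClass} contains a Markov law.
\end{theorem}

We first measure how far a law is from being Markov.

\begin{notation}
A {\bf test} is a pair $\theta=(q,g)$ with $q\in J$ and $g$ bounded and Borel.
For $P\in\M(\mu)$ and $t\in J$ we set
\[
\Lambda^\theta_P(t):=\big\|\E^P[g(X_q)|\F_t]\big\|_{L^2(P)}^2,\qquad
\lambda^\theta_P(t):=\big\|\E^P[g(X_q)|X_{t\wedge q}]\big\|_{L^2(P)}^2,
\]
and $\Delta^\theta_P:=\Lambda^\theta_P-\lambda^\theta_P$. For a finite list
$\Theta$ of tests, $\Lambda_P^\Theta$, $\lambda_P^\Theta$ and $\Delta_P^\Theta$
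denote the sums over the list. For $\varepsilon>0$ we put
\[
\K(\Theta,\varepsilon):=\{P\in\K:\Delta_P^\Theta(t)<\varepsilon
\text{ for every }t\in J\}.
\]
\end{notation}

The number $\Delta^\theta_P(t)$ is the squared distance between the two
conditional expectations, and it vanishes for $t\ge q$. Thus $P$ is Markov if
and only if $\Delta_P^\theta\equiv0$ for every test.

\begin{lemma}\label{Semi}
Assume Hypothesis \ref{HypClass}. Then $\Lambda^\theta_P(t)$ is non-decreasing
in $t$ and lower semicontinuous in $P$. The function
$(t,P)\mapsto\lambda^\theta_P(t)$ is lower semicontinuous on $J\times\K$.
\end{lemma}

\begin{proof}
Monotonicity is Jensen's inequality. Moreover
\begin{align*}
\Lambda^\theta_P(t)&=\sup_H\E^P[2Hg(X_q)-H^2],\\
\lambda^\theta_P(t)&=\sup_h\E^P[2h(X_{t\wedge q})g(X_q)-h(X_{t\wedge q})^2].
\end{align*}
Here $H$ runs over the linear combinations of products involving times $\le t$,
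and $h$ over the bounded Lipschitz functions. All these expectations are
continuous in $P$ by Lemma \ref{Topology}. Those of the second line are
continuous in $t$ uniformly in $P\in\K$, by item 3 of Hypothesis
\ref{HypClass}. They are therefore jointly continuous.
\end{proof}

\begin{lemma}\label{Paste}
Let $R=P\otimes_rQ$ and let $\Theta$ be a finite list of tests. Let $\Theta'$ be
the list obtained by replacing each $(q,g)$ with $q>r$ by $(r,Q_{r,q}[g])$, for
a bounded Borel version of $Q_{r,q}[g]$.
\begin{enumerate}
\item For $t\le r$ we have $\Lambda_R^\Theta(t)=\Lambda_P^{\Theta'}(t)$ and
$\Delta_R^\Theta(t)=\Delta_P^{\Theta'}(t)$.
\item For $t>r$ we have $\Delta^\Theta_R(t)\le\Delta^\Theta_Q(t)$.
\item $\Delta_R^\Theta(r)=0$ and $\Lambda_R^\Theta(r)=\lambda_Q^\Theta(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to consider one test $\theta=(q,g)$. If $q\le r$, the assertions
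hold because $R=P$ on $\F_r$ and because, for $t\ge q$, both $\Lambda^\theta(t)$
and $\lambda^\theta(t)$ equal $\int g^2d\mu_q$ under every law of $\M(\mu)$.

Let $q>r$. By \eqref{CondConcat}, $\E^R[g(X_q)|\F_r]=Q_{r,q}[g](X_r)$. This
gives item 3 and, by the tower property, item 1. For $r<t<q$ we have
$\lambda_R^\theta(t)=\lambda_Q^\theta(t)$, and \eqref{CondConcat} gives
\[
\Lambda_R^\theta(t)=\big\|\E^Q[g(X_q)|\F_{r,t}]\big\|^2_{L^2(Q)}
\le\Lambda^\theta_Q(t).
\]
For $t\ge q$, both sides in item 2 vanish.
\end{proof}

The next lemma shows that finitely many concatenations make a law almost Markov
at all times simultaneously.

\begin{lemma}\label{Greedy}
Under Hypothesis \ref{HypClass}, every set $\K(\Theta,\varepsilon)$ is non-empty.
\end{lemma}

\begin{proof}
We omit the superscript $\Theta$. If $t_n\uparrow t$ in $J$ and $P\in\K$, Lemma
\ref{Semi} gives $\Delta_P(t)\ge\limsup_n\Delta_P(t_n)$. So for
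$P\in\K\setminus\K(\Theta,\varepsilon)$ the set
$\{t:\Delta_P(t)\ge\varepsilon\}$ has a largest element $\tau(P)$.

Start from any $P^0\in\K$. As long as $P^k\notin\K(\Theta,\varepsilon)$, put
\[
\tau_k:=\tau(P^k),\qquad P^{k+1}:=P^k\otimes_{\tau_k}P^k\in\K.
\]
By items 2 and 3 of Lemma \ref{Paste}, $\Delta_{P^{k+1}}(t)<\varepsilon$ for all
$t\ge\tau_k$. If the construction continues, then $\tau_{k+1}<\tau_k$, and
\[
\Lambda_{P^{k+1}}(\tau_{k+1})\le\Lambda_{P^{k+1}}(\tau_k)
=\lambda_{P^k}(\tau_k)\le\Lambda_{P^k}(\tau_k)-\varepsilon.
\]
Since $\Lambda$ is finite and non-negative, the construction stops.
\end{proof}

We call $\K$ {\bf minimal} if it satisfies Hypothesis \ref{HypClass} and none
of its proper subsets does.

\begin{proposition}\label{Density}
If $\K$ is minimal, every set $\K(\Theta,\varepsilon)$ is dense in $\K$.
\end{proposition}

\begin{proof}
Let $\K'\subset\K$ be the intersection of the closures of all the sets
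$\K(\Theta,\varepsilon)$. Any finitely many of these sets contain another one,
obtained by joining the lists and taking the smallest $\varepsilon$. By Lemma
\ref{Greedy} and compactness, $\K'$ is non-empty. It is closed and inherits item
3 of Hypothesis \ref{HypClass}. If it satisfies item 2, minimality gives
$\K'=\K$, which is the assertion.

Let $P,Q\in\K'$ and $r\in J$. Fix $\Theta$, $\varepsilon$ and an open
neighborhood $U$ of $P\otimes_rQ$. By continuity in the second argument, there is
\[
Q'\in\K(\Theta,\varepsilon)\quad\text{with}\quad P\otimes_rQ'\in U.
\]
Let $\Theta'$ be the list associated with $\Theta$, $r$ and $Q'$ in Lemma
\ref{Paste}. The law $P$ belongs to the closure of $\K(\Theta',\varepsilon)$.
By continuity in the first argument, there is
\[
P'\in\K(\Theta',\varepsilon)\quad\text{with}\quad R:=P'\otimes_rQ'\in U.
\]
Then $R\in\K$. By Lemma \ref{Paste},
$\Delta_R^\Theta(t)=\Delta_{P'}^{\Theta'}(t)<\varepsilon$ for $t\le r$, and
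$\Delta_R^\Theta(t)\le\Delta_{Q'}^\Theta(t)<\varepsilon$ for $t>r$. So $U$ meets
$\K(\Theta,\varepsilon)$. As $U$, $\Theta$ and $\varepsilon$ were arbitrary,
$P\otimes_rQ\in\K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Selection}]
By compactness, the intersection of a chain of sets satisfying Hypothesis
\ref{HypClass} satisfies it too. By Zorn's lemma we may assume that $\K$ is
minimal.

Let $D$ be a countable dense subset of $J$ which contains the countably many
points of $J$ that are isolated from the left. Let $\mathcal L$ consist of $1$
and of the finite products of functions $\rho(\cdot,z)$, with $z$ in a countable
dense subset of $S$. These functions are bounded and Lipschitz. By the monotone
class theorem, their span is dense in every $L^2(\mu_t)$.

For $\theta\in D\times\mathcal L$ and $s\in D$, consider on $\K$ the function
\[
F_{\theta,s}(P):=\Lambda_P^\theta(s)-\min_{t\in J,\ t\ge s}\lambda_P^\theta(t).
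\]
By Lemma \ref{Semi} and the compactness of $J$, it is a difference of two
bounded lower semicontinuous functions. The discontinuity points of a lower
semicontinuous function $\ell$ lie in the boundaries of the open sets
$\{\ell>c\}$, $c\in\mathbb Q$, and these boundaries are nowhere dense. By
Baire's theorem in the compact Hausdorff space $\K$, there is $P^*\in\K$ at which
the countably many functions $F_{\theta,s}$ are all continuous.

If $P\in\K(\theta,\varepsilon)$ and $t\ge s$, then
$\Lambda_P^\theta(s)\le\Lambda_P^\theta(t)<\lambda_P^\theta(t)+\varepsilon$.
So $F_{\theta,s}\le\varepsilon$ on a dense set, by Proposition \ref{Density}.
This holds for every $\varepsilon$, hence $F_{\theta,s}(P^*)\le0$. In other words,
\begin{equation}\label{Key}
\Lambda^\theta_{P^*}(s)\le\lambda^\theta_{P^*}(t)
\quad\text{for all }\theta\in D\times\mathcal L,\ s\in D,\ t\in J,\ s\le t.
\end{equation}

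If $t\in D$, we take $s=t$ and get $\Delta_{P^*}^\theta(t)=0$. If $t\notin D$,
we take $s_n\in D$ increasing to $t$. Then $X_{s_n}\to X_t$ in probability, so
$\F_t$ and $\bigvee_n\F_{s_n}$ have the same completion. By martingale
convergence, $\Lambda^\theta_{P^*}(s_n)\to\Lambda^\theta_{P^*}(t)$, and
\eqref{Key} again gives $\Delta_{P^*}^\theta(t)=0$.

We have shown that $\E^{P^*}[g(X_q)|\F_t]=\E^{P^*}[g(X_q)|X_t]$ for all $t\in J$,
$g\in\mathcal L$ and $q\in D$ with $q>t$. Continuity in probability extends this
to all $q>t$ in $J$. Density extends it to all bounded Borel $g$.
\end{proof}

\section{Martingale problems and their Markov solutions}\label{S4}

Let $E$ be a Polish space, $T>0$, and $V:[0,T]\to\R$ a continuous non-decreasing
function. Let $\D(a)$ be a set of real Borel functions on $[0,T]\times E$. For
each $\phi\in\D(a)$, let $a(\phi)$ be another such function.

\begin{definition}\label{DefMP}
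Let $X$ be a jointly measurable $E$-valued process with marginals
$(\mu_t)_{t\in[0,T]}$, and put $m(dt,dx):=\mu_t(dx)dV_t$. We call $X$ a
{\bf solution} of the martingale problem $(\D(a),a,V)$ if, for all
$\phi\in\D(a)$, we have $a(\phi)\in L^1(m)$, $\phi(t,\cdot)\in L^1(\mu_t)$ for
every $t$, and
\begin{equation}\label{MP}
\E\big[H(\phi(t,X_t)-\phi(s,X_s))\big]=\int_s^t\E[Ha(\phi)(r,X_r)]\,dV_r
\end{equation}
for all $s<t$ and all bounded $\sigma(X_r:r\le s)$-measurable $H$.
\end{definition}

As in \cite[Section 4.3]{EK}, path regularity is not part of the definition. It
is recovered from the operator in Section \ref{S6}. Condition \eqref{MP} says
that \eqref{IntroMP} is a martingale for the completed natural filtration
$(\bar\F_t)$ of $X$. We write $\G_t:=\bar\F_{t+}$ for $t<T$ and
$\G_T:=\bar\F_T$.

\begin{hypothesis}\label{HypSep}
There are $\phi_1,\phi_2,\ldots\in\D(a)$ such that, for each $t$, the map
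$x\mapsto\Phi(t,x):=(\phi_j(t,x))_{j\ge1}\in\R^{\mathbb N}$ is injective.
\end{hypothesis}

We assume it from now on. By the Lusin--Souslin theorem, there is a Borel map
$\Xi:[0,T]\times\R^{\mathbb N}\to E$ with $\Xi(t,\Phi(t,x))=x$. Consequently, a
process $X$ has a measurable modification as soon as $\Phi(t,X_t)$ is continuous
in probability outside a countable set. We say that a law is a solution if it is
the law of a solution.

\begin{lemma}\label{Basic}
Let $X$ be a solution.
\begin{enumerate}
\item For $\phi\in\D(a)$, the map $t\mapsto\phi(t,X_t)\in L^1$ has one-sided
limits everywhere, and so is continuous outside a countable set.
\item The set $\mathcal N:=\{t:\G_t\ne\bar\F_t\}$ is countable.
\item If $P,Q\in\M(\mu)$ are solutions, so is $P\otimes_rQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from martingale convergence, since the integral in
\eqref{IntroMP} is continuous in $L^1$.

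By item 1 and Hypothesis \ref{HypSep}, $L^2(\bar\F_T)$ is separable. Its
subspaces $L^2(\G_t)\ominus L^2(\bar\F_t)$ are pairwise orthogonal, which gives
item 2.

For item 3, a measurable modification exists by item 1. Since \eqref{MP} is
additive in the interval, we may assume $t\le r$ or $s\ge r$. In the first case
it is the identity for $P$. In the second, it suffices to take $H=H_1H_2$ with
$H_1$ measurable for $\F_r$ and $H_2$ for $\F_{r,s}$. By \eqref{Concat}, it then
becomes the identity for $Q$ with $\E^P[H_1|X_r]H_2$ in place of $H$.
\end{proof}

We can now state the main result. The proof is in Appendix \ref{A}. It consists
in enlarging the time set by the one-sided limits at the fixed discontinuities,
so that Theorem \ref{Selection} applies.

\begin{theorem}\label{Main}
Assume Hypothesis \ref{HypSep}, and let $X$ be a solution of the martingale
problem $(\D(a),a,V)$. There is a Markov solution $\tilde X$ such that
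$\tilde X_t$ and $X_t$ have the same law for every $t\in[0,T]$.
\end{theorem}

\begin{remark}\label{Sharp}\leavevmode
\begin{enumerate}
\item The theorem extends to $\R_+$ by concatenating Markov solutions on the
intervals $[n,n+1]$.
\item By Lemma \ref{Basic}, $\tilde X$ is also Markov for $(\G_t)$ at all but
countably many times. Exceptional times cannot be avoided. The only solution of
$\dot x=2\,\mathrm{sgn}(x)\sqrt{|x|}$ with marginals
$\frac12(\delta_{t^2}+\delta_{-t^2})$ is $X_t=\xi t^2$, with $\xi$ a fair sign.
Here $X_0=0$, while $\xi$ is $\G_0$-measurable. In particular, no strong Markov
selection has these marginals.
\item The kernels $P_{s,t}(x,\cdot)$ of $\tilde X$ are defined for $\mu_s$-a.e.
$x$. We do not claim a family indexed by all starting points, as in \cite{BR}.
Under our assumptions there may be no solution from a given point. Nor do we
claim time-homogeneous kernels when $a$ is time-homogeneous.
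\end{enumerate}
\end{remark}

For diffusions with bounded continuous coefficients, Krylov's selection shows
that uniqueness of the strong Markov family of solutions implies well-posedness
\cite[Section 12.2]{SV}. The following criterion needs no regularity and
concerns a single initial law.

\begin{corollary}\label{Unique}
Assume Hypothesis \ref{HypSep}. If there is at most one Markov solution with
initial law $\mu_0$, then there is at most one solution with initial law
$\mu_0$. Both statements are understood in law.
\end{corollary}

\begin{proof}
Let $P$ be a solution with initial law $\mu_0$. By Theorem \ref{Main}, a Markov
solution $Q$ with that initial law exists, and every solution with that initial
law has the marginals of $Q$.

Fix $s<t$ and $A\in\F_s$, and put $P':=P\otimes_sQ$. The solutions $P$ and $P'$
agree on $\F_s$, so $R:=\one_AP+\one_{A^c}P'$ is a law which agrees with them on
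$\F_s$. On intervals after $s$, \eqref{MP} for $R$ is the sum of \eqref{MP} for
$P$ with $\one_AH$ and for $P'$ with $\one_{A^c}H$. So $R$ is a solution with
initial law $\mu_0$. It therefore has the same marginal at time $t$ as $P'$,
which means that, for bounded Borel $g$,
\[
\E^P[\one_Ag(X_t)]=\E^{P'}[\one_Ag(X_t)]=\E^P\big[\one_AQ_{s,t}[g](X_s)\big].
\]
Thus $P$ is Markov, and $P=Q$.
\end{proof}

\section{Pseudo-PDEs and BSDEs along a flow of marginals}\label{S5}

Let $\mu=(\mu_t)$ be the marginals of an arbitrary solution. We adapt to this
situation the notion of solution introduced in \cite[Definition 5.13]{BR}. The
following conditions involve the solution only through $\mu$.

\begin{hypothesis}\label{HypData}\leavevmode
\begin{enumerate}
\item For $i\le d$, we have $\psi_i,\psi_i^2\in\D(a)$ and $a(\psi_i)\in L^2(m)$,
and $a(\psi_i^2)-2\psi_ia(\psi_i)$ is bounded.
\item $g\in L^2(\mu_T)$.
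\item $f:[0,T]\times E\times\R\times\R^d\to\R$ is Borel and uniformly Lipschitz
in its last two variables, and $f(\cdot,\cdot,0,0)\in L^2(m)$.
\end{enumerate}
\end{hypothesis}

\begin{definition}
Let $P\in\M(\mu)$ be a Markov solution. A pair $(u,v)$ of Borel functions in
$L^2(m)$, with values in $\R\times\R^d$, is a {\bf decoupled mild solution} of
\eqref{IntroPDE} relative to $P$ if, with $h:=f(\cdot,\cdot,u,v)$, the equations
\begin{equation}\label{Mild}
\left\{\begin{aligned}
u(s,\cdot)&=P_{s,T}[g]+\int_s^TP_{s,r}[h(r,\cdot)]\,dV_r,\\
u\psi_i(s,\cdot)&=P_{s,T}[g\psi_i(T,\cdot)]
-\int_s^TP_{s,r}\big[(v_i+ua(\psi_i)-\psi_ih)(r,\cdot)\big]\,dV_r
\end{aligned}\right.
\end{equation}
hold in $L^1(\mu_s)$ for every $s\in[0,T]$ and $i\le d$.
\end{definition}

\begin{theorem}\label{PseudoPDE}
Assume Hypotheses \ref{HypSep} and \ref{HypData}. There is a Markov solution
$P\in\M(\mu)$. Relative to any such $P$, equation \eqref{IntroPDE} has a
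decoupled mild solution $(u,v)$, unique up to $m$-null sets. In the filtration
$(\G_t)$, the solution $(Y,M)$ of
\begin{equation}\label{BSDE}
Y_t=g(X_T)+\int_t^Tf(r,X_r,Y_r,Z_r)\,dV_r-(M_T-M_t),\qquad
Z=\frac{d\langle M,M[\psi]\rangle}{dV},
\end{equation}
satisfies $(Y_t,Z_t)=(u,v)(t,X_t)$, $dV\otimes dP$-a.e.
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{Main}. For the rest we follow the scheme of
\cite{BR}.

{\it The BSDE.} Write $\psi_i(t,X_t)=M[\psi_i]_t+A_t$. By \eqref{MP}, the
function $t\mapsto\E[\psi_i^2(t,X_t)]$ is continuous. So are $\E[A_t^2]$ and
$\E[M[\psi_i]_tA_t]=\E[M[\psi_i]_TA_t]$. Hence $M[\psi_i]$ is continuous in
$L^2$, and it has a c\`adl\`ag version which is a $(\G_t)$-martingale. We use
this version and the corresponding version of $\psi_i(\cdot,X)$. Integration by
parts gives
\[
d\langle M[\psi_i]\rangle_t=(a(\psi_i^2)-2\psi_ia(\psi_i))(t,X_t)\,dV_t.
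\]
The density is bounded, the data are square integrable and the driver is
Lipschitz. Under these conditions, \cite[Theorem 3.3 and Appendix A]{BR} states
that \eqref{BSDE} has a unique square integrable solution with $M_0=0$, and that
the Picard iterates $(Y^k,Z^k)$ started from $0$ converge to $(Y,Z)$ in
$L^2(dV\otimes dP)$.

{\it The linear case.} Suppose that the driver is a function $h\in L^2(m)$. Let
$u(s,x)$ be a jointly Borel version of
$\E[g(X_T)+\int_s^Th(r,X_r)dV_r|X_s=x]$. One is obtained by differentiating along
refining finite partitions which generate the Borel sets of $E$. Then
$\E[Y_s|X_s]=u(s,X_s)$ for every $s$. By the Markov property, $Y_s=u(s,X_s)$ for
$s\notin\mathcal N$. Note that $dV$ does not charge the countable set
$\mathcal N$.

For $s<t$ outside $\mathcal N$, the increments of $M$ and $M[\psi_i]$ over
$[s,t]$ are measurable for the completion of $\F^s$. Hence
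\[
\E\Big[\int_s^tZ^i_r\,dV_r\Big|\G_s\Big]
=\E\big[(M_t-M_s)(M[\psi_i]_t-M[\psi_i]_s)\big|\G_s\big]
\]
is a function of $X_s$. We divide by $V_t-V_s$ and let $t\downarrow s$. By
Lebesgue's differentiation theorem in $L^2(P)$, $Z_s$ is a function of $X_s$ for
$dV$-a.e. $s$. So $Z=v(\cdot,X)$ a.e., with $v\in L^2(m)$.

By integration by parts,
\[
Y_t\psi_i(t,X_t)-\int_0^t(v_i+ua(\psi_i)-\psi_ih)(r,X_r)\,dV_r
\]
is a local martingale. Its supremum is integrable, so it is a martingale.
Conditioning on $X_s$ gives the second line of \eqref{Mild}.

For this $h$, the first line of \eqref{Mild} determines $u$. If $v'$ also
satisfies the second line, the Markov property shows that
$\int_0^\cdot(v-v')(r,X_r)dV_r$ is a martingale. It is continuous and of finite
variation, so $v=v'$ $m$-a.e.

{\it The general case.} By induction, every Picard iterate is a.e. a function
of $(t,X_t)$. Such functions form a closed subspace of $L^2(dV\otimes dP)$, so
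$f(t,X_t,Y_t,Z_t)=h(t,X_t)$ a.e. for some $h\in L^2(m)$. The linear case for this
$h$ gives existence and the representation. Conversely, let $(u,v)$ be a
decoupled mild solution. The linear case with $h=f(\cdot,\cdot,u,v)$ produces a
solution of \eqref{BSDE} with $(Y,Z)=(u,v)(\cdot,X)$ a.e. This gives uniqueness.
\end{proof}

\section{Applications}\label{S6}

\subsection{Kellerer's theorem in every dimension}

\begin{theorem}\label{Kellerer}
Let $(\mu_t)_{t\in[0,T]}$ be probabilities on $\R^d$ with finite first moments.
The following are equivalent.
\begin{enumerate}
\item $t\mapsto\int\varphi\,d\mu_t$ is non-decreasing for every convex
$\varphi:\R^d\to\R$.
\item There is a Markov martingale with marginals $(\mu_t)$.
\end{enumerate}
If $t\mapsto\mu_t$ is weakly right-continuous, the martingale can be taken
c\`adl\`ag.
\end{theorem}

\begin{proof}
Item 2 implies item 1 by Jensen's inequality. Assume item 1. Strassen's theorem
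\cite[Theorem 8]{Str} states that a sequence of laws on $\R^d$ increasing in
convex order is the sequence of marginals of a martingale. So for each finite
$F\subset[0,T]$, the set of $P\in\M(\mu)$ under which $(X_t)_{t\in F}$ is a
martingale in its own filtration is non-empty. These sets decrease with $F$ and
are closed by Lemma \ref{Topology}. They therefore have a common element, under
which $X$ is a martingale.

This martingale is continuous in $L^1$ outside a countable set, so it has a
measurable modification. That modification solves the martingale problem in
which $\D(a)$ consists of the $d$ coordinate functions and $a=0$. Theorem
\ref{Main} gives item 2.

If $\mu$ is right-continuous, the $L^1$ limit $X_{t+}$ has law $\mu_t$ and
satisfies $\E[X_{t+}|X_t]=X_t$. The strict convexity of $\sqrt{1+|x|^2}$ gives
$X_{t+}=X_t$ a.s. A martingale which is right-continuous in $L^1$ has a
c\`adl\`ag modification.
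\end{proof}

\subsection{Fokker--Planck equations and Markovian projection}

We take $E=\R^d$, $V_t=t$, $\D(a)=C_b^2(\R^d)$ and
\begin{align*}
a(\phi)(t,x)={}&b(t,x)\cdot\nabla\phi(x)
+\tfrac12\mathrm{Tr}\big(\alpha(t,x)\nabla^2\phi(x)\big)\\
&+\int\big(\phi(x+y)-\phi(x)-\one_{|y|\le1}\,y\cdot\nabla\phi(x)\big)K(t,x,dy).
\end{align*}
Here $b$ and $\alpha$ are Borel, $\alpha$ is symmetric and non-negative, and $K$
is a Borel kernel of L\'evy measures. We put
$\kappa:=|b|+|\alpha|+\int(1\wedge|y|^2)K(\cdot,\cdot,dy)$ and use the condition
\begin{equation}\label{Integ}
\int_0^T\!\!\int\kappa(t,x)\,\mu_t(dx)\,dt<\infty.
\end{equation}

\begin{proposition}\label{Paths}
If $\mu$ is the family of marginals of a solution and satisfies \eqref{Integ},
there is a c\`adl\`ag Markov solution with marginals $\mu$. It is continuous if
$K=0$.
\end{proposition}

\begin{proof}
Let $X$ be given by Theorem \ref{Main}. For $\phi\in C_b^2$, \eqref{MP} applied
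to $\phi$ and $\phi^2$ gives
\[
\E|\phi(X_t)-\phi(X_s)|^2\le C\,\E\int_s^t\kappa(r,X_r)\,dr.
\]
So $M[\phi]$ is continuous in $L^1$, and $\phi(X)$ has a c\`adl\`ag modification.

Let $\phi_R(x):=\varphi(x/R)$, where $\varphi$ is smooth, takes values in $[0,1]$,
vanishes near $0$ and equals $1$ for $|x|\ge1$. The process
$\phi_R(X)+\int_0^\cdot|a(\phi_R)|(r,X_r)dr$ is a non-negative submartingale. By
Doob's inequality,
\[
\mathbb P\Big(\sup_{t\in\mathbb Q\cap[0,T]}|X_t|>R\Big)
\le\int\phi_R\,d\mu_T+\|a(\phi_R)\|_{L^1(m)}.
\]
The right-hand side tends to $0$ as $R\to\infty$, by dominated convergence.
Together with the c\`adl\`ag modifications of the processes $\arctan X^i$, this
gives a c\`adl\`ag modification of $X$ with values in $\R^d$.

Let $K=0$ and $\phi(x)=\arctan x_i$. For a constant $c$,
\[
a((\phi-c)^4)=4(\phi-c)^3a(\phi)+6(\phi-c)^2\,\nabla\phi\cdot\alpha\nabla\phi.
\]
Expanding the fourth power and applying \eqref{MP} to the powers of $\phi$, we get
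\[
\E|\phi(X_t)-\phi(X_s)|^4\le
C\,\E\int_s^t|\phi(X_r)-\phi(X_s)|^2\kappa(r,X_r)\,dr.
\]
The sum of the right-hand sides over a partition tends to $0$ with the mesh, by
dominated convergence. By Fatou's lemma, $\phi(X)$ has no jumps.
\end{proof}

In the rest of the paper $K=0$. A {\bf solution of the Fokker--Planck equation}
is a weakly continuous curve of probabilities which satisfies \eqref{Integ} and,
in the sense of distributions,
\begin{equation}\label{FP}
\partial_t\mu_t=\tfrac12\sum_{i,j}\partial_{ij}(\alpha_{ij}\mu_t)
-\sum_i\partial_i(b_i\mu_t).
\end{equation}

\begin{theorem}\label{Superposition}
Every solution of the Fokker--Planck equation is the family of marginals of a
continuous Markov process which is a weak solution of
\begin{equation}\label{SDE}
dX_t=b(t,X_t)\,dt+\alpha^{1/2}(t,X_t)\,dW_t.
\end{equation}
\end{theorem}

\begin{proof}
Trevisan's superposition principle \cite[Theorem 2.5]{Tre} states that such a
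curve is the family of marginals of a continuous solution of the martingale
problem. Proposition \ref{Paths} gives a continuous Markov solution. A continuous
solution of the martingale problem is a weak solution of \eqref{SDE} on an
extension of the probability space.
\end{proof}

\begin{corollary}\label{Gyongy}
Let $\xi_t=\xi_0+\int_0^t\beta_r\,dr+\int_0^t\sigma_r\,dW_r$ be an It\^o process
in $\R^d$ with $\E\int_0^T(|\beta_r|+|\sigma_r|^2)dr<\infty$. Let $b$ and $\alpha$
be Borel functions such that, for a.e. $t$,
\[
b(t,\xi_t)=\E[\beta_t|\xi_t],\qquad
\alpha(t,\xi_t)=\E[\sigma_t\sigma_t^\top|\xi_t].
\]
Then \eqref{SDE} has a weak solution which is a Markov process and has the same
one-dimensional marginals as $\xi$.
\end{corollary}

\begin{proof}
By It\^o's formula, the marginals of $\xi$ solve \eqref{FP}. They satisfy
\eqref{Integ} by Jensen's inequality.
\end{proof}

\subsection{Nonlinear Markov processes}

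Let now $b$ and $\alpha$ also depend on a probability measure. A curve solves the
nonlinear Fokker--Planck equation if the coefficients $b(t,x,\mu_t)$ and
$\alpha(t,x,\mu_t)$ are Borel and the curve solves the corresponding linear
equation. Let $\mathcal P_0$ be a set of probabilities on $\R^d$. A {\bf flow}
assigns to each $(s,\zeta)\in[0,T]\times\mathcal P_0$ a $\mathcal P_0$-valued
solution $\mu^{s,\zeta}$ on $[s,T]$, with $\mu_s^{s,\zeta}=\zeta$ and
\[
\mu_t^{s,\zeta}=\mu_t^{r,\mu_r^{s,\zeta}},\qquad s\le r\le t.
\]

\begin{theorem}\label{McKean}
For every flow there are Markov laws $P^{s,\zeta}$ on $C([s,T],\R^d)$ with the
following properties.
\begin{enumerate}
\item $P^{s,\zeta}$ has marginals $\mu^{s,\zeta}$ and solves \eqref{SDE} with the
coefficients evaluated along these marginals.
\item For $r\in[s,T]$, the restriction of $P^{s,\zeta}$ to $[r,T]$ is
$P^{r,\mu_r^{s,\zeta}}$.
\end{enumerate}
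\end{theorem}

The conditional law of the future given the past at time $r$ thus depends only
on $r$, $X_r$ and the law of $X_r$. This is the nonlinear Markov property of
\cite{McK,RR}.

\begin{proof}
Consider the families with the required properties which are defined on a subset
of $[0,T]\times\mathcal P_0$ containing $\{T\}\times\mathcal P_0$ and invariant
under the flow. By Zorn's lemma there is a maximal one. Suppose that $(s,\zeta)$
is not in its domain, and write $\mu=\mu^{s,\zeta}$. The times $r$ for which
$(r,\mu_r)$ is in the domain form an interval $[r_0,T]$ or $(r_0,T]$.

In the second case, the laws $P^{r,\mu_r}$, $r>r_0$, are consistent and define a
continuous Markov solution on $(r_0,T]$. By \eqref{Integ} and Doob's inequality,
it has an a.s. limit at $r_0$, whose law is $\mu_{r_0}$. Adding this limit does
not enlarge the completed past at any time $t>r_0$. In both cases we therefore
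have a Markov solution on $[r_0,T]$ which is compatible with the family.

We concatenate it with a Markov solution on $[s,r_0]$ given by Theorem
\ref{Superposition}. The restrictions of the result to the intervals $[r,T]$
extend the family to all the points $(r,\mu_r)$. This contradicts maximality.
\end{proof}

\subsection{Curves in Wasserstein space}

Let $(E,d_E)$ be a complete separable metric space and $1<p<\infty$. We write
$W_p$ for the Wasserstein distance and $|\dot\gamma|$ for the metric derivative
of a curve $\gamma$; see \cite{AGS}.

\begin{theorem}\label{Wasserstein}
Let $(\mu_t)_{t\in[0,T]}$ be absolutely continuous for $W_p$, with
$|\dot\mu|\in L^p(0,T)$. There is a Markov process $X$ with marginals $\mu$ and
absolutely continuous paths such that
\[
\E\int_0^T|\dot X_t|^p\,dt=\int_0^T|\dot\mu_t|^p\,dt.
\]
\end{theorem}

\begin{proof}
Let $\K$ be the set of $P\in\M(\mu)$ such that
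\[
\|d_E(X_s,X_t)\|_{L^p(P)}\le\int_s^t|\dot\mu_r|\,dr\quad\text{for all }s<t.
\]
Each constraint is closed. Finitely many of them can be met by concatenating
optimal couplings, so $\K\neq\emptyset$ by compactness. Minkowski's inequality
shows that $\K$ is stable under concatenation. Item 3 of Hypothesis
\ref{HypClass} holds with $\rho=d_E\wedge1$. By Theorem \ref{Selection}, $\K$
contains a Markov law.

Under this law, let $w_n$ be the step function equal to $d_E(X_s,X_t)/(t-s)$ on
each interval $[s,t)$ of the $n$-th dyadic partition of $[0,T]$. By Jensen's
inequality, $\E\|w_n\|_p^p\le\int_0^T|\dot\mu_t|^pdt$. By Fatou's lemma, the same
bound holds for $\E\liminf_n\|w_n\|_p^p$. For almost every path, take a weak
limit $w\in L^p(0,T)$ along a subsequence attaining this lower limit. Then
$d_E(X_s,X_t)\le\int_s^tw$ for all dyadic $s<t$. The path thus extends from the
dyadic times to an absolutely continuous curve with energy at most
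$\liminf_n\|w_n\|_p^p$. By continuity in probability, the extension is a
modification of $X$.

This proves one inequality. The other follows from
$W_p(\mu_s,\mu_t)^p\le(t-s)^{p-1}\int_s^t\E|\dot X_r|^pdr$.
\end{proof}

\begin{appendices}

\section{Proof of Theorem \ref{Main}}\label{A}

Let $X$ be a solution with marginals $\mu$.

\medskip\noindent
{\it Step 1. Countably many test functions suffice.}
For $\phi,\phi'\in\D(a)$, the martingale property gives
\[
\sup_t\|(\phi-\phi')(t,\cdot)\|_{L^1(\mu_t)}
\le\|(\phi-\phi')(T,\cdot)\|_{L^1(\mu_T)}+\|a(\phi)-a(\phi')\|_{L^1(m)}.
\]
The right-hand side is a separable pseudometric on $\D(a)$. We enlarge the
sequence $(\phi_j)$ of Hypothesis \ref{HypSep} so that it is dense, and define
$\Phi$ and $\Xi$ accordingly. A measurable process with marginals $\mu$ which
satisfies \eqref{MP} for every $\phi_j$ is then a solution. We set
\[
S:=\R^{\mathbb N},\quad
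\rho(z,z'):=\sum_j2^{-j}(1\wedge|z^j-z'^j|),\quad
\chi_j(r,z):=a(\phi_j)(r,\Xi(r,z)).
\]

\medskip\noindent
{\it Step 2. The time set.}
By Lemma \ref{Basic}, there is a sequence $(t_k)$ in $[0,T]$ containing the
discontinuities of all the maps $t\mapsto\phi_j(t,X_t)\in L^1$. Put
\[
\iota(t):=t+\sum_k2^{-k}\big(\one_{t\ge t_k}+\one_{t>t_k}\big),
\]
and let $J$ be the closure of $\iota([0,T])$. This compact set consists of the
points $\iota(t)$, the points $\iota(t_k-)$ with $t_k>0$ and the points
$\iota(t_k+)$ with $t_k<T$. The inverse of $\iota$ extends to a non-decreasing
$1$-Lipschitz map $\pi:J\to[0,T]$.

Define $\zeta_{\iota(t)}:=\Phi(t,X_t)$. Define $\zeta_{\iota(t_k\pm)}$ by the
corresponding one-sided limits, taken in $L^1$ coordinate by coordinate. Each map
$c\mapsto\zeta^j_c\in L^1$ is continuous on $J$, hence uniformly continuous and
bounded. Let $\nu_c$ be the law of $\zeta_c$.

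\medskip\noindent
{\it Step 3. The class of laws.}
We denote by $Z$ the canonical process on $S^J$. Let $\K$ be the set of
$Q\in\M(\nu)$ under which $Z$ is continuous in probability and
\begin{equation}\label{MPJ}
\E^Q\big[H(Z^j_{c'}-Z^j_c)\big]
=\int_{\pi(c)}^{\pi(c')}\E^Q\big[H\chi_j(r,Z_{\iota(r)})\big]\,dV_r
\end{equation}
for all $j$, all $c<c'$ in $J$ and all bounded $\F_c$-measurable $H$. The
integrand is measurable in $r$ because $Z$ has a measurable modification. It is
bounded by $\|H\|_\infty k_j(r)$, where
$k_j(r):=\int|a(\phi_j)(r,\cdot)|\,d\mu_r$ is $dV$-integrable. By the monotone
class theorem, it suffices to check \eqref{MPJ} for products $H$. We now verify
Hypothesis \ref{HypClass}.

{\it The set $\K$ is non-empty.} Attach the $\sigma$-fields $\bar\F_{t-}$,
$\bar\F_t$ and $\bar\F_{t+}$ to the points $\iota(t-)$, $\iota(t)$ and
$\iota(t+)$ respectively when $t$ is one of the $t_k$, and $\bar\F_t$ to
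$\iota(t)$ otherwise. The process $\zeta$ is adapted to this filtration on $J$.
By martingale convergence,
$\zeta^j_c-\int_0^{\pi(c)}a(\phi_j)(r,X_r)dV_r$ is the conditional expectation of
$M[\phi_j]_T$ given the $\sigma$-field attached to $c$. So the law of $\zeta$
belongs to $\K$.

{\it It is stable under concatenation.} Let $P,Q\in\K$ and $e\in J$. Under
$P\otimes_eQ$, the process $Z$ is continuous in probability. Note that
$\pi(c)<r<\pi(c')$ implies $c<\iota(r)<c'$, and that $dV$ has no atoms. So for
$c'\le e$, \eqref{MPJ} is the identity for $P$. For $c\ge e$, write a product $H$
as $H_1H_2$, with $H_1$ measurable for $\F_e$ and $H_2$ for $\F_{e,c}$. By
\eqref{Concat}, \eqref{MPJ} is then the identity for $Q$ with $\E^P[H_1|Z_e]H_2$
in place of $H$. The case $c<e<c'$ follows by addition.

{\it It satisfies item 3.} Let $\gamma(x):=\sqrt{1+x^2}$ and
\[
B(x,y):=\gamma(y)-\gamma(x)-\gamma'(x)(y-x)\ge0.
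\]
We apply \eqref{MPJ} with $H=\gamma'(Z_c^j)$. Since $|\gamma'|\le1$ and $Z$ has
the marginals of $\zeta$, every $Q\in\K$ satisfies
\[
\E^Q\big[B(Z^j_c,Z^j_{c'})\big]\le\E|\zeta^j_{c'}-\zeta^j_c|
+\int_{\pi(c)}^{\pi(c')}k_j(r)\,dV_r.
\]
The right-hand side does not depend on $Q$, and tends to $0$ uniformly as
$c'-c\to0$. For each $R$ there is $\beta_R>0$ with $B(x,y)\ge\beta_R|x-y|^2$ on
$[-R,R]^2$. Therefore
\[
\E^Q\big[1\wedge|Z^j_{c'}-Z^j_c|\big]
\le\Big(\beta_R^{-1}\,\E^Q\big[B(Z^j_c,Z^j_{c'})\big]\Big)^{1/2}
+\frac2R\sup_{e\in J}\E|\zeta_e^j|.
\]
Letting $c'-c\to0$ and then $R\to\infty$, and summing over $j$, we obtain item 3.

{\it It is closed.} The bound of item 3 passes to the closure $\overline\K$.
Every law of $\overline\K$ is thus continuous in probability, and is determined
by its restriction to a countable dense subset of $J$. So the compact space
$\overline\K$ injects continuously into a metrizable space, and is itself
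metrizable. Let $Q^n\in\K$ converge to $Q$, and let $H$ be a product. By Lemma
\ref{Topology}, the left-hand side of \eqref{MPJ} converges, and so does the
integrand for every $r$ with $k_j(r)<\infty$. By dominated convergence, $Q\in\K$.

\medskip\noindent
{\it Step 4. Conclusion.}
By Theorem \ref{Selection}, $\K$ contains a Markov law $Q$. Take a measurable
modification of $Z$ under $Q$ and put
\[
\tilde X_t:=\Xi(t,Z_{\iota(t)}),\qquad t\in[0,T].
\]
Since $Z_{\iota(t)}$ has the law of $\Phi(t,X_t)$, the variable $\tilde X_t$ has
law $\mu_t$, and $Z_{\iota(t)}=\Phi(t,\tilde X_t)$ a.s. So $\tilde X_t$ and
$Z_{\iota(t)}$ generate the same completed $\sigma$-field, and $\tilde X$ is
Markov. Finally, \eqref{MPJ} with $c=\iota(s)$ and $c'=\iota(t)$ gives \eqref{MP}
for every $\phi_j$. By Step 1, $\tilde X$ is a solution. \qed

\end{appendices}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e.
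{\it Gradient Flows in Metric Spaces and in the Space of Probability Measures}.
Birkh\"auser, second edition, 2008.

\bibitem{ABG} S. Athreya, V. S. Borkar and N. Gadhiwala.
Controlled martingale problems and their Markov mimics.
{\it SIAM J. Control Optim.}, 62, 2024.

\bibitem{BR} A. Barrasso and F. Russo.
Martingale driven BSDEs, PDEs and other related deterministic problems.
arXiv preprint, 2017; version of November 2020.

\bibitem{Bor} V. S. Borkar.
On extremal solutions to stochastic control problems.
{\it Appl. Math. Optim.}, 24:317--330, 1991.

\bibitem{BJ} C. Boubel and N. Juillet.
The Markov-quantile process attached to a family of marginals.
{\it J. \'Ec. polytech. Math.}, 9:1--62, 2022; and the companion paper,
On absolutely continuous curves in the Wasserstein space over $\R$ and their
representation by an optimal Markov process.

\bibitem{BS} G. Brunick and S. Shreve.
Mimicking an It\^o process by a solution of a stochastic differential equation.
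{\it Ann. Appl. Probab.}, 23:1584--1628, 2013.

\bibitem{Ell} R. Ellis.
Distal transformation groups. {\it Pacific J. Math.}, 8:401--405, 1958.

\bibitem{EK} S. N. Ethier and T. G. Kurtz.
{\it Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Fig} A. Figalli.
Existence and uniqueness of martingale solutions for SDEs with rough or
degenerate coefficients. {\it J. Funct. Anal.}, 254:109--153, 2008.

\bibitem{Gyo} I. Gy\"ongy.
Mimicking the one-dimensional marginal distributions of processes having an
It\^o differential. {\it Probab. Theory Related Fields}, 71:501--516, 1986.

\bibitem{HR} F. Hirsch and B. Roynette.
On $\R^d$-valued peacocks. {\it ESAIM Probab. Stat.}, 17:444--454, 2013.

\bibitem{Kel} H. G. Kellerer.
Markov-Komposition und eine Anwendung auf Martingale.
{\it Math. Ann.}, 198:99--122, 1972.

\bibitem{Kry} N. V. Krylov.
On the selection of a Markov process from a system of processes and the
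construction of quasi-diffusion processes.
{\it Math. USSR Izv.}, 7:691--709, 1973.

\bibitem{Lis} S. Lisini.
Characterization of absolutely continuous curves in Wasserstein spaces.
{\it Calc. Var. Partial Differential Equations}, 28:85--120, 2007.

\bibitem{Low} G. Lowther.
Fitting martingales to given marginals. arXiv:0808.2319, 2008.

\bibitem{McK} H. P. McKean.
A class of Markov processes associated with nonlinear parabolic equations.
{\it Proc. Nat. Acad. Sci. U.S.A.}, 56:1907--1911, 1966.

\bibitem{Nad} N. Nadirashvili.
Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly
elliptic operators.
{\it Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 24:537--549, 1997.

\bibitem{Nam} I. Namioka.
Separate continuity and joint continuity.
{\it Pacific J. Math.}, 51:515--531, 1974.

\bibitem{PRS} G. Pammer, B. A. Robinson and W. Schachermayer.
A regularized Kellerer theorem in arbitrary dimension.
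{\it Ann. Appl. Probab.}, 35, 2025.

\bibitem{PP} E. Pardoux and S. Peng.
Backward stochastic differential equations and quasilinear parabolic partial
differential equations.
In {\it Lecture Notes in Control and Inform. Sci.} 176, pages 200--217.
Springer, 1992.

\bibitem{RR} M. Rehmeier and M. R\"ockner.
On nonlinear Markov processes in the sense of McKean.
{\it J. Theoret. Probab.}, 38, 2025.

\bibitem{Str} V. Strassen.
The existence of probability measures with given marginals.
{\it Ann. Math. Statist.}, 36:423--439, 1965.

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan.
{\it Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{Tre} D. Trevisan.
Well-posedness of multidimensional diffusion processes with weakly
differentiable coefficients. {\it Electron. J. Probab.}, 21, no. 22, 2016.

\end{thebibliography}

\end{document}
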